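\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth Siegel discs: the exact arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree at least two, or a transcendental meromorphic function with finitely many singular values. Suppose $f$ has a fixed point of multiplier $e^{2\pi i\alpha}$, where $\alpha$ is irrational with convergents $p_n/q_n$. We prove that this point is the centre of a Siegel disc bounded by a $C^\infty$ Jordan curve if and only if $\alpha$ is a Brjuno number and
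$\frac{q_n}{\log q_n}\sum_{k>n}\frac{\log q_{k+1}}{q_k}\to\infty$.
The proof also shows that the Brjuno condition is necessary for linearizability in this whole class. In particular, Douady's conjecture holds for rational maps.
\end{abstract}
\maketitle

\section{Introduction}

We call $f$ a \emph{map of finite type} if it is a rational map of degree at least two, or a transcendental meromorphic (possibly entire) function on $\C$ with finitely many critical and asymptotic values. A Siegel disc is \emph{smooth} if its boundary in $\Ch$ is a $C^\infty$ embedded circle. For an irrational $\alpha$ with convergents $p_n/q_n$, put
\[
T_n=\sum_{k>n}\frac{\log q_{k+1}}{q_k}.
\]
The number $\alpha$ is a \emph{Brjuno number} if this series converges.

\subsection*{Previous results}
P\'erez-Marco \cite{PM} constructed the first smooth Siegel discs that are relatively compact in the domain of the map. Avila, Buff and Ch\'eritat \cite{ABC04} found smooth Siegel discs in the quadratic family, and Buff and Ch\'eritat \cite{BC07} obtained other prescribed regularities. Geyer \cite{G08} proved that if $f(z)=z+\cdots$ is meromorphic with only one non-zero singular value, then $e^{2\pi i\alpha}f$ has a smooth Siegel disc for a dense set of $\alpha$. The most general result is due to Avila, Buff and Ch\'eritat \cite{ABC20}: density holds in every non-degenerate family that is Lipschitz in $\alpha$. In these theorems $\alpha$ comes from a limiting process that depends on the family. They give no criterion for a given $\alpha$.

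Every germ with Brjuno rotation number is linearizable \cite{Br,Ru}. Douady \cite{Do} conjectured the converse for rational maps of degree at least two. Yoccoz \cite{Yo} proved it for quadratic polynomials, and it was extended to some special families, such as $\lambda ze^z$ \cite{G01,G19}. Recently Dudko, Luo and Zhang \cite{DLZ}, using a reduction of Buff, Ch\'eritat and Roesch \cite{BCR}, proved it for all polynomials. They record the rational case as a conjecture.

\subsection*{New results}
Define
\[
\cS=\Big\{\alpha \text{ Brjuno}:\ \lim_{n\to\infty}\frac{q_nT_n}{\log q_n}=\infty\Big\}.
\]
In both theorems, $f$ is a map of finite type with a fixed point of multiplier $e^{2\pi i\alpha}$, and $\alpha$ is irrational.

\begin{main}\label{A}
The fixed point is the centre of a smooth Siegel disc if and only if $\alpha\in\cS$. If $f$ is transcendental, such a disc is bounded.
\end{main}

\begin{main}\label{B}
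The fixed point is linearizable if and only if $\alpha$ is a Brjuno number.
\end{main}

Theorem~\ref{A} identifies exactly the set of rotation numbers in Geyer's theorem, allows any finite number of singular values, and shows that the set does not depend on the map. To my knowledge both implications are new even for quadratic polynomials. Theorem~\ref{B} extends the polynomial case to all rational maps and to families such as $\lambda(e^z-1)$, $\lambda\sin z$ and $\lambda\tan z$. Its proof is independent of \cite{Yo,BCR,DLZ}. For rational and entire $f$, both theorems apply to periodic points, by passing to an iterate.

Explicit examples are now immediate. Choose finitely many partial quotients arbitrarily, and continue with $a_{n+1}=\lceil\exp(q_n/n^2)\rceil$. Then
\[
\frac1{n^2}\le\frac{\log q_{n+1}}{q_n}\le \frac1{n^2}+\frac{\log(4q_n)}{q_n}
\]
for large $n$, so $\alpha\in\cS$. In particular $\cS$ is dense.

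\subsection*{Method}
We study the largest radius $R_n$ on which $f$ can be linearized up to an error $q_n^{-K}$. Two facts about $q=q_n$ are combined.
\begin{enumerate}
\item The iterate $f^q$ has only $O(q)$ singular values. Hence if $f^q$ is extremely close to the identity on an almost invariant disc, the disc can be enlarged (Section~\ref{s:ext}).
\item The maps $e^\tau f$ have boundedly many attracting cycles. Hence $f^q-\id$ cannot decay too quickly towards the centre of such a disc (Section~\ref{s:dbl}).
\end{enumerate}
Together they show that $\log(R_n/R_{n+1})$ is at least a constant times $(\log q_{n+1})/q_n$, up to a summable error. Both theorems are deduced from this.

Several ideas are borrowed. Perturbing a map to create too many attracting cycles goes back to Fatou. Following the period $q$ points as the multiplier varies is central to the work of Buff and Ch\'eritat \cite{BC06}. Almost invariant discs of a different kind, the pseudo-Siegel discs of Dudko and Lyubich, underlie \cite{DLZ}. Lemma~\ref{l:WV} is a rescaling argument in the style of Wiman--Valiron and Zalcman, and Lemma~\ref{l:KAM} is a Newton scheme in the style of R\"ussmann \cite{Ru}.

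\section{Approximate linearizations}

Write $D(z,r)$ for an open Euclidean disc, $\D_r=D(0,r)$, $\D=\D_1$ and $\lambda=e^{2\pi i\alpha}$. We use classical function theory freely: the theorems of Koebe, Schottky and Borel--Carath\'eodory, the three circles theorem, and extremal length \cite{Ah,Po}. From continued fractions we use, for large $n$,
\begin{equation}\label{e:cf}
\begin{gathered}
|q_n\alpha-p_n|<\frac1{q_{n+1}},\qquad
|\lambda^j-1|\ge\frac2{q_n}\quad(0<j<q_n),\\
\sum_{k\ge n}\frac{\log q_k}{q_k}=O\Big(\frac{\log q_n}{q_n}\Big).
\end{gathered}
\end{equation}

Let $S\subset\Ch$ be the finite set of critical and asymptotic values of $f$. The following facts are standard; see \cite{Be,EL}.
\begin{itemize}
\item[(F1)] $f$ is a covering map over $\Ch\setminus S$.
\item[(F2)] Let $D$ be a disc and $v\in D$, with $D\cap S\subset\{v\}$. Every component $\Omega$ of $f^{-1}(D)$ is simply connected. The restriction $f|_\Omega$ is either a proper map onto $D$ or a universal covering of $D\setminus\{v\}$.
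\item[(F3)] Every attracting cycle attracts a singular value. So for each M\"obius map $\nu$, the map $\nu\circ f$ has at most $|S|$ attracting cycles.
\end{itemize}

\subsection*{Normalization}
By Brjuno's theorem, it suffices to prove both theorems assuming that the fixed point has a Siegel disc $\Delta$. We assume this from now on. Let $\phi:\D\to\Delta$ be conformal with $f(\phi(w))=\phi(\lambda w)$.

The map $f$ is injective on $\Delta$, and all but finitely many points have at least two preimages. So some point outside $\Delta$ is mapped into $\phi(\D_{1/200})$. We conjugate by a M\"obius map so that this point is $\infty$, and so that $\phi(0)=0$ and $\phi'(0)=1$. By Koebe's theorem $|f(\infty)|<1/100$. Fix $B>1$ such that $f$ is defined and $|f|<1/100$ on $\{|z|\ge B\}$.

If $f$ is transcendental, its essential singularity is now a finite point $z_*$. Let $\Sigma\subset\C$ consist of the poles of $f$, together with $z_*$ if it exists.

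\subsection*{Charts}
Let $0<\eps\le1/10$. An \emph{$(r,\eps)$-chart} is a univalent map $\psi:\D_r\to\C$ with $\psi(0)=0$ and $\psi'(0)=1$, such that on $\D_{re^{-\eps}}$
\[
f\circ\psi=\psi\circ g,\qquad g(w)=\lambda we^{u(w)},
\]
where $u$ is holomorphic, $u(0)=0$ and $|u|\le\eps$. A chart remains a chart if we decrease $r$ or increase $\eps$. The map $\phi$ is a $(1,\eps)$-chart for every $\eps$.

\begin{lemma}\label{l:bd}
If $\psi$ is an $(r,\eps)$-chart with $r\ge1/2$, then $|\psi|<B$ on $\D_{re^{-\eps}}$, and $r\le2B$.
\end{lemma}
\begin{proof}
If $|\psi(w)|\ge B$, then $|\psi(g(w))|<1/100$. Koebe's estimates give in turn $|g(w)|<4/100$, $|w|<1/20$ and $|\psi(w)|<1$, a contradiction. The Schwarz lemma then gives $re^{-\eps}\le B$.
\end{proof}

Let $K\ge6$ be an integer; it will be fixed in Section~\ref{s:dbl}. An \emph{$n$-chart} is an $(r,q_n^{-K})$-chart with $r\ge1/2$. Let $R_n$ be the supremum of the radii of $n$-charts. Then
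\[
1\le R_{n+1}\le R_n\le 2B .
\]

\begin{thm}\label{t:key}
For a suitable $K$ there are $c_*,C_*>0$ such that, for all large $n$,
\[
\log\frac{R_n}{R_{n+1}}\ \ge\ \frac{c_*\log q_{n+1}-C_*\log q_n}{q_n}.
\]
\end{thm}

We abbreviate $p=p_n$, $q=q_n$, $Q=q_{n+1}$ and $\omega=e^{2\pi ip/q}$. We call $n$ \emph{resonant} if $Q\ge q^K$. Positive constants $c,C$ and implied constants may depend on $f$ and on parameters described as fixed, but not on $n$ or on the chart. Up to the end of Section~\ref{s:dbl} they do not depend on $K$. We always take $n$ large, and how large may depend on $K$.

For an $n$-chart $\psi$ of radius $r$ and for $t>0$, put
\[
U_t=\psi(\D_{re^{-t/q}}).
\]
These discs shrink as $t$ grows. Fix $0<t<t'$. For $|w|\le re^{-t/q}$, Koebe's and Cauchy's estimates give
\begin{equation}\label{e:koebe}
\frac cq\le|\psi'(w)|\le Cq,\qquad
\frac cq\le\Big|\frac{w\psi'(w)}{\psi(w)}\Big|\le Cq,\qquad
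\dist(U_{t'},\partial U_t)\ge \frac{c}{q^{2}}.
\end{equation}
If $n$ is resonant, then for the same $w$
\begin{equation}\label{e:iter}
g^j(w)=\omega^jw\exp O(q^{1-K})\qquad(0\le j\le2q),
\end{equation}
and likewise with $\lambda$ in place of $\omega$. In particular $f^j(U_{t'})\subset U_t$ for $j\le 2q$.

To compare different charts we use the germ
\[
\Lambda(z)=z\exp\Big(\frac1{q^2}\sum_{0\le i,j<q}\log\frac{f^{i+j}(z)}{\lambda^{i+j}z}\Big),
\]
where the logarithms vanish at $0$.

\begin{lemma}\label{l:cmp}
Let $n$ be large and resonant.
\begin{itemize}
\item[(a)] For an $n$-chart $\psi$ of radius $r$, the germ $\Lambda\circ\psi$ extends holomorphically to $|w|\le rq^{-3/q}$, and equals $w\exp O(q^{-3})$ there.
\item[(b)] If $\psi_1,\psi_2$ are $n$-charts with radii at least $s$, then
$\psi_1(\D_{sq^{-4/q}})\subset\psi_2(\D_{sq^{-3/q}})$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\ell(w)=\log(\psi(w)/w)=\sum_{k\ge1}\ell_kw^k$. Since $\re\ell\ge-\log4$, Carath\'eodory's inequality gives $|\ell_k|\le3r^{-k}$. By definition,
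\begin{equation}\label{e:Lam}
\log\frac{\Lambda(\psi(w))}w=\frac1{q^2}\sum_{0\le i,j<q}\Big(\ell(g^{i+j}(w))+\log\frac{g^{i+j}(w)}{\lambda^{i+j}w}\Big).
\end{equation}
We have $w\ell'(w)=O(q)$ by \eqref{e:koebe}. By \eqref{e:iter}, the right side is therefore $\sum_{q\mid k}\ell_kw^k+O(q^{2-K})$. This proves (a).

For (b), note that $|\Lambda|=\prod|f^{i+j}|^{1/q^2}$ does not depend on the chart. By (a), its values on the first set are smaller than its values on the boundary of the second. The first set is connected and contains $0$, so the inclusion follows.
\end{proof}

\section{Enlarging a chart}\label{s:ext}

\begin{lemma}\label{l:loop}
There is $\eta\in(0,1/2)$ with the following property. If $\gamma$ is a closed curve in $\D_{B+1}\setminus\Sigma$ and $f(\gamma)$ lies in a disc of radius $20\eta$, then $\gamma$ has winding number zero about every point of $\Sigma$.
\end{lemma}
\begin{proof}
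Choose a circle $|z|=B'>B+1$ on which $f\neq f(\infty)$. Take $40\eta$ smaller than the minimum of $|f-f(\infty)|$ on this circle, and smaller than all distances between distinct finite points of $S$. The curve $\gamma$ lies in a component $\Omega$ of the preimage of the given disc. This component misses $\Sigma$, and it is simply connected by (F2). If it contained $\infty$ it would meet the circle, contrary to the choice of $\eta$. So $\Omega\subset\C\setminus\Sigma$.
\end{proof}

Fix a finite set $Z\supset S\cup\{\infty\}$ such that every holomorphic map $\chi:\D\to\Ch\setminus Z$ with $|\chi(0)|\le B$ satisfies
\begin{equation}\label{e:Z}
|\chi-\chi(0)|<\eta/2\quad\text{on }\D_{3/4}.
\end{equation}
It suffices to include a fine square grid in $\D_{B+1}$, and to apply Schottky's theorem to $(\chi-a)/(a'-a)$, where $a,a'$ are adjacent grid points next to $\chi(0)$. Fix
\[
\kappa=\frac1{45|Z|}.
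\]
This number does not depend on $K$.

\begin{prop}\label{p:ext}
For every $K\ge6$ there is $K'$ such that the following holds for all large resonant $n$. If $\psi$ is an $n$-chart of radius $r$ and
\begin{equation}\label{e:hyp}
|f^q-\id|\le q^{-K'}\quad\text{on }U_\kappa,
\end{equation}
then there is an $n$-chart of radius at least $re^{\kappa/q}$.
\end{prop}

\begin{proof}
Put $\delta=q^{-3}$, $M=q^{3K}$ and $\Gamma=\partial U_{4\kappa}$. By \eqref{e:koebe}, $\delta$ is much smaller than the distance between $\partial U_t$ and $\partial U_{t'}$ for fixed $t\ne t'$. The number $K'\ge 3K+9$ is chosen in Step 2.

Let $P$ consist of those points $f^j(z)$, with $z\in Z$ and $0\le j\le q$, that are defined, together with the $q$ points $x_k=\psi(re^{-4\kappa/q}e^{2\pi ik/q})$ of $\Gamma$. Then $|P|\le3|Z|q$. Give $\Ch\setminus P$ its hyperbolic metric of curvature $-1$, whose area is less than $2\pi|P|$.

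Call a path \emph{admissible} if it starts on $\Gamma$, stays at Euclidean distance greater than $\delta$ from $P$, and has hyperbolic length less than $1$. Let $V$ be the union of $U_{3\kappa}$ and all admissible paths. It is a domain.

\smallskip
\emph{Step 1. Every bounded simply connected domain $V'\supset V$ has conformal radius at least $re^{\kappa/q}$ at $0$.}

Let $\sigma$ be the maximum of the hyperbolic density and the function that equals $1/\delta$ on $\{\dist(\cdot,P)<2\delta\}$ and $0$ elsewhere. The $\sigma$-area of the plane is at most $6\pi|P|\le18\pi|Z|q$.

Consider a path that starts on $\Gamma$ and has $\sigma$-length less than $1$. If it comes within $\delta$ of $P$, it stays in $\{\dist(\cdot,P)<2\delta\}$. It then has Euclidean length less than $\delta$, so it lies in $U_{3\kappa}$. Otherwise it is admissible. In both cases it lies in $V$.

Hence the annulus $V'\setminus\overline{U_{4\kappa}}$ has modulus at least $1/(18\pi|Z|q)$. By Gr\"otzsch's inequality, the logarithms of the conformal radii of $V'$ and $U_{4\kappa}$ differ by at least $2\pi/(18\pi|Z|q)=5\kappa/q$.

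\smallskip
\emph{Step 2. The map $f^q$ is close to the identity on $V$.}

Let $\gamma$ be an admissible path starting at $z_0=\psi(w_0)$. Let $\pi_0:\D\to\Ch\setminus P$ be a universal covering with $\pi_0(0)=z_0$. Put $d=|\psi'(w_0)|/q\ge cq^{-2}$. By Koebe's theorems, $D(z_0,2c'd)\subset U_{3\kappa}$ for a constant $c'>0$, and for a suitable $k$
\[
|z_0-x_k|\le Cd,\qquad cd\le|x_{k+1}-x_k|\le Cd .
\]
Schottky's theorem for $(\pi_0-x_k)/(x_{k+1}-x_k)$ gives $|\pi_0-z_0|\le Cd$ on $\D_{1/2}$. So $\pi_0(\D_{c''})\subset D(z_0,c'd)$ for a constant $c''\in(0,1/2)$. By \eqref{e:hyp} and Rouch\'e's theorem, $f^q$ has an inverse branch $h:D(z_0,c'd)\to U_{3\kappa}$ with $|h-\id|\le q^{-K'}$.

There are holomorphic maps $\pi_k:\D\to\Ch\setminus Z$, for $1\le k\le q$, with
\[
f\circ\pi_k=\pi_{k-1},\qquad \pi_k(0)=f^{q-k}(h(z_0)).
\]
Indeed, $\pi_{k-1}$ omits $S$, so it lifts by (F1). The lift omits $Z$ because $f^k\circ\pi_k=\pi_0$ omits $P$. All the points $\pi_k(0)$ lie in $U_{2\kappa}\subset\D_B$, so \eqref{e:Z} applies to every $\pi_k$.

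On $\D_{c''}$ we have $\pi_q=h\circ\pi_0$, and hence $|\pi_q-\pi_0|\le q^{-K'}$. On $\D_{3/4}$ we have $|\pi_q-\pi_0|\le1$. By the three circles theorem,
\[
|\pi_q-\pi_0|\le\eps_1:=q^{-\theta K'}\quad\text{on }\D_{2/3},
\]
where $\theta\in(0,1)$ depends only on $c''$. We choose $K'=(3K+9)/\theta$, so that $\eps_1=\delta^3/M$.

Put $N_\gamma=\pi_q(\D_{2/3})$. Then
\begin{equation}\label{e:Ng}
|f^q-\id|\le\eps_1\text{ on }N_\gamma,\qquad \diam f^j(N_\gamma)\le\eta\quad(0\le j\le q).
\end{equation}
We claim that $N_\gamma$ contains $D(z,\delta/8)$ for each $z\in\gamma$. The lift of $\gamma$ by $\pi_0$ starting at $0$ lies in $\D_{1/2}$. The corresponding branch of $\pi_0^{-1}$ on $D(z,\delta)$ maps $D(z,\delta/4)$ into $\D_{2/3}$, by the Schwarz--Pick lemma. The claim follows from Rouch\'e's theorem applied to $\pi_q\circ\pi_0^{-1}$.

It follows by induction that $|f^{kq}(z)-z|\le k\eps_1<\delta/16$ for $z\in\gamma$ and $k\le M+2$. The same holds for $z\in U_{3\kappa}$, by \eqref{e:hyp}. Write $i=kq+j$ with $0\le j<q$. For $i\le M+q$ we obtain
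\[
\diam f^i(\gamma)\le\eta,\qquad f^i(U_{3\kappa})\subset U_{2\kappa}.
\]
By \eqref{e:Ng} and Cauchy's estimate, $f^j$ is $(C/\delta)$-Lipschitz on $D(z,\delta/16)$ for $z\in\gamma$. So $|f^{i+q}-f^i|\le C\eps_1/\delta\le\delta$ on $\gamma$ for $i\le M$.

Set $U=U_{2\kappa}$ and $\Omega=U\cup\bigcup_{0\le i\le M}f^i(V)$. We have shown that $\Omega$ is a domain in $\D_{B+1}\setminus\Sigma$ with two properties:
\begin{itemize}
\item[(i)] $f,\dots,f^q$ are holomorphic on $\Omega$, and $|f^q-\id|\le\delta$ there;
\item[(ii)] each point of $\Omega$ is joined to $U$ by a path $\beta$ in $\Omega$ with $\diam f^j(\beta)\le\eta$ for $0\le j\le q$.
\end{itemize}

\smallskip
\emph{Step 3. Let $\mathcal A=\{re^{-4\kappa/q}\le|w|\le re^{-\kappa/q}\}$. For large $n$, the $\psi$-image of every path in $\mathcal A$ of length at most $100r/q$ has diameter at most $\eta$.}

By Koebe distortion, it suffices to show that $|\psi'|=o(q)$ on $|w|=re^{-2\kappa/q}$, uniformly over charts satisfying \eqref{e:hyp}. Suppose this fails along a sequence of levels $n$, charts and points $w$. Then the sets $\psi(D(w,\kappa r/(10q)))\subset U_\kappa\subset\D_B$ contain discs of a fixed radius. Along a subsequence they all contain one disc $D$.

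By \eqref{e:iter}, $f^j(D)\cap D=\emptyset$ for $0<j<q$. By \eqref{e:hyp}, $f^q(D)\cap D\ne\emptyset$. These two statements cannot both hold for two different values of $q$, which is a contradiction.

\smallskip
\emph{Step 4. Every closed curve in $\Omega$ has winding number zero about each $a\in\Sigma$.}

Fix a branch of $\log(z-a)$ on $U_\kappa$. Subdivide the curve finely and join the subdivision points to $U$ using (ii). It then suffices to consider a path $\beta$ in $\Omega$ with endpoints in $U$ and
\[
\diam f^j(\beta)\le3\eta\qquad(0\le j\le q),
\]
and to show that continuation along $\beta$ returns the fixed branch. Only finitely many excursions of $\beta$ outside $\overline U$ leave $U_\kappa$, and we treat each of them separately. So we may assume instead that $\beta$ lies in $\Omega\setminus U$ and has endpoints
\[
\psi(re^{-2\kappa/q}e^{2\pi is_1}),\quad\psi(re^{-2\kappa/q}e^{2\pi is_2}),\qquad 0\le s_2-s_1\le\tfrac12 .
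\]
Let $I\subset\partial U$ be the arc with angles in $[s_1,s_2]$. By Lemma~\ref{l:loop}, it suffices to show that $f(\beta\cup I)$ lies in a disc of radius $20\eta$.

For $1\le j\le q$, the path $f^j(\beta)$ misses $U_{4\kappa}$. Indeed, $f^j(y)\in U_{4\kappa}$ implies $f^q(y)\in U_{3\kappa}$, and then $y\in U$ by (i). Extend both ends of $f^j(\beta)$ to $\Gamma$ by $\psi$-images of radial segments. This gives a path $\beta_j$ in the closed Jordan disc $\Ch\setminus U_{4\kappa}$. By Step 3, $\diam\beta_j\le5\eta$. By \eqref{e:iter}, its endpoints have angles $s_1+jp/q+o(1/q)$ and $s_2+jp/q+o(1/q)$. Call the first endpoint $y_j$.

Let $k$ be an integer with $1\le k\le q(s_2-s_1)-1$. Choose $j$ with $(j-1)p\equiv k\pmod q$. We have
\[
s_1<s_1+k/q<s_2<s_2+k/q<s_1+1,
\]
and all the gaps are at least $1/q$. So the endpoints of $\beta_1$ and $\beta_j$ are linked on $\Gamma$, and the two paths intersect. Thus $|y_j-y_1|\le10\eta$. This also holds for $k=0$, $j=1$.

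Every point of $f(I)$ has angle within $3/q$ of the angle of one of these points $y_j$. By Step 3 it lies within $\eta$ of that point. Hence $f(\beta\cup I)$ lies within $11\eta$ of $y_1$, as required.

\smallskip
\emph{Step 5. The new chart.}

For $0\le i\le M$, let $V_i$ be the union of the domain $\bigcup_{j\le i}f^j(V)$ and the interiors of all Jordan curves in it. These are increasing simply connected domains in $\D_{B+1}$. By Step 4 they miss $\Sigma$, so $f$ is holomorphic on them. The argument principle gives $f(V_i)\subset V_{i+1}$.

Let $\chi_i:\D_{\rho_i}\to V_i$ be conformal with $\chi_i(0)=0$ and $\chi_i'(0)=1$. By Step 1,
\[
re^{\kappa/q}\le\rho_0\le\dots\le\rho_M\le B+1.
\]
Put $\eps=q^{-K}$, so that $M=\eps^{-3}$. For some $i<M$ we have $\rho_{i+1}/\rho_i=1+O(\eps^3)$.

Consider $\iota=\chi_{i+1}^{-1}\circ\chi_i$ and $\hat f=\chi_{i+1}^{-1}\circ f\circ\chi_i$. The functions $\iota(w)/w$ and $\hat f(w)/(\lambda w)$ equal $1$ at $0$, and have modulus at most $1+O(\eps^3)$ by the Schwarz lemma. By Borel--Carath\'eodory, both are $1+O(\eps^2)$ on $|w|\le\rho_ie^{-\eps/2}$. By Rouch\'e's theorem, $\iota^{-1}\circ\hat f$ is defined on $\D_{\rho_ie^{-\eps}}$ and equals $\lambda w(1+O(\eps^2))$ there. So $\chi_i$ is a $(\rho_i,\eps)$-chart.
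\end{proof}

\section{A growth bound for $f^q-\id$}\label{s:dbl}

\begin{lemma}\label{l:WV}
For each integer $s\ge1$ there is $C_s$ with the following property. Let $\Theta$ be holomorphic on $\D$, and let $\mathcal C$ be an open sector with vertex $0$ and opening $\pi/4$. If $\Theta$ takes each value at most $s$ times on $\{\Theta'\in\mathcal C\}$, then
\[
\sup_{\D_{1/2}}|\Theta|\le C_s\sup_{\D_{1/8}}|\Theta| .
\]
\end{lemma}
\begin{proof}
Otherwise there are such pairs $(\Theta_N,\mathcal C_N)$ with $\sup_{\D_{1/2}}|\Theta_N|>3^N\sup_{\D_{1/8}}|\Theta_N|$. The maximum of $|\Theta_N(z)|(3/4-|z|)^N$ on $|z|\le 3/4$ is then attained at a point $z_N$ with $1/8\le|z_N|<3/4$. Put
\[
a_N=\frac{3/4-|z_N|}{N}\,\frac{z_N}{|z_N|},\qquad v_N(\xi)=\frac{\Theta_N(z_N+a_N\xi)}{\Theta_N(z_N)} .
\]
By maximality, $|v_N(\xi)|\le(1-\re\xi/N+O(N^{-2}))^{-N}$, locally uniformly in $\C$. So a subsequence converges to an entire function $v$ with $|v(\xi)|\le|e^\xi|$ and $v(0)=1$. By Liouville's theorem, $v(\xi)=e^\xi$.

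The condition $\Theta_N'\in\mathcal C_N$ says that $v_N'$ lies in a certain sector of opening $\pi/4$. We may assume that the bisecting directions of these sectors converge to some $e^{iy}$. By Hurwitz's theorem, $v_N$ takes the value $e^{iy}$ near each of the points $i(y+2\pi k)$, $0\le k\le s$. At these $s+1$ solutions, $v_N'\to e^{iy}$. This contradicts the hypothesis.
\end{proof}

\begin{prop}\label{p:dbl}
If $K$ is large enough, there is $C_2$ such that for all large resonant $n$, all $n$-charts and all $t\ge1$,
\[
\sup_{U_\kappa}|f^q-\id|\le q^{C_2}e^{C_2t}\,\sup_{U_t}|f^q-\id| .
\]
\end{prop}

\begin{proof}
\emph{Step 1. Perturbing the multiplier.}
For $\re\zeta<0$ put $\Psi(\zeta)=\psi(re^{\zeta/q})$ and $J=\Psi/(q\Psi')$. Both have period $2\pi iq$. Also $\Psi(\zeta)=\Psi(\zeta')$ only if $\zeta-\zeta'\in2\pi iq\mathbb Z$. The map $f$ lifts under $\Psi$ to
\[
F(\zeta)=\zeta+2\pi iq\alpha+q\,u(re^{\zeta/q}).
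\]
On $\re\zeta\le-\kappa/10$, estimate \eqref{e:koebe} and Cauchy's estimate give $J=O(q)$, $J'=O(q)$ and $F'=1+O(q^{1-K})$.

Apply Koebe's theorem to $\log\Psi$, whose derivative is $1/(qJ)$. It shows that for $|\tau|\le q^{-4}$, multiplication by $e^\tau$ lifts on this half-plane to a map
\[
M_\tau=\id+O(q^2|\tau|),\qquad\text{with}\quad\partial_\tau M_\tau|_{\tau=0}=qJ.
\]
For $\re\zeta\le-\kappa/8$ and $0\le j\le q$ we get
\begin{equation}\label{e:orb}
\begin{aligned}
(M_\tau\circ F)^j(\zeta)&=\zeta+2\pi ijp+O(1/q),\\
F^j(\zeta)&=\zeta+2\pi ijp+O(q^{2-K}).
\end{aligned}
\end{equation}

Define $G(\tau,\zeta)=(M_\tau\circ F)^q(\zeta)-2\pi ipq$, which is a lift of $(e^\tau f)^q$. Put
\[
X(\zeta)=G(0,\zeta)-\zeta=O(q^{2-K}).
\]
By the chain rule, and since $p$ is prime to $q$,
\begin{gather*}
\partial_\tau G(0,\zeta)=\sum_{j=1}^q(F^{q-j})'(F^j(\zeta))\,qJ(F^j(\zeta))=q^2m(\zeta)+O(q^{5-K}),\\
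\text{where}\quad m(\zeta)=\frac1q\sum_{j=1}^qJ(\zeta+2\pi ij).
\end{gather*}
For $\re\zeta\le-\kappa/4$ and $|\tau|\le q^{-4}/2$, Cauchy's estimates now give
\begin{equation}\label{e:G}
\partial_\zeta G=1+O(1/q),\qquad \partial_\tau G=q^2m(\zeta)+O(q^{5-K}+q^8|\tau|).
\end{equation}

\smallskip
\emph{Step 2. Chains of discs on which $m$ is almost constant.}
The function $m$ has period $2\pi i$. So $m(\zeta)=\mu(W)$ with $W=e^\zeta$, where $\mu$ is holomorphic on $\D$, $\mu(0)=1$, and $|\mu|\le Cq$ for $|W|\le e^{-\kappa/8}$.

Let $W_i$ be the zeros of $\mu$ in $|W|\le e^{-\kappa/6}$, repeated according to multiplicity. Jensen's formula gives $\sum_i(1+\log(1/|W_i|))\le C\log q$. Divide $\mu$ by the Blaschke factors of $\D_{e^{-\kappa/8}}$ with these zeros, and apply Borel--Carath\'eodory to the logarithm of the quotient. This gives, for $\re\zeta\le-\kappa/4$,
\begin{equation}\label{e:m}
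\Big|\frac{m'(\zeta)}{m(\zeta)}\Big|\le Ch(\zeta),\qquad h(\zeta):=|W|\Big(\log q+\sum_i\frac1{|W-W_i|}\Big).
\end{equation}
We have
\[
\int_\D \frac{dA(W)}{|W|\,|W-W_i|}\le C\Big(1+\log\frac1{|W_i|}\Big).
\]
So the area integral of $h$ over $\{\re\zeta<0,\ 0\le\im\zeta\le2\pi\}$ is at most $C\log q$.

By Fubini's theorem there are a horizontal half-line and a vertical segment of length $2\pi$, on a line $\re\zeta=x\in[-\kappa,-\kappa/2]$, along which $\int h\,|d\zeta|\le C\log q$. By periodicity, every point $\zeta_*$ with $\re\zeta_*=x$ is reached from $-\infty$ by a path with $\int h\,|d\zeta|\le C\log q$. This path consists of a horizontal half-line followed by a vertical segment of length at most $2\pi$. By \eqref{e:m}, $|m|\ge q^{-C}$ along it.

For $\zeta$ on this path, put $\rho(\zeta)=c_0/(1+h(\zeta))$, where $c_0\le\kappa/4$ is a small constant. If $\zeta'\in D(\zeta,\rho(\zeta))$, then $|e^{\zeta'}-W|\le2c_0|W-W_i|$ for all $i$. So, for $c_0$ small enough, throughout this disc
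\[
\frac12\le\frac{1+h(\zeta')}{1+h(\zeta)}\le2,\qquad \Big|\log\frac{m(\zeta')}{m(\zeta)}\Big|\le\frac1{10}.
\]
Let $\zeta_0$ be the point of the path with real part $-t-1$. Obtain $\zeta_{k+1}$ from $\zeta_k$ by moving a length $\rho(\zeta_k)/4$ along the path, and shorten the last step so that $\zeta_N=\zeta_*$. Each full step contributes at least $c_0/8$ to $\int(1+h)|d\zeta|$. With $\rho_k=\rho(\zeta_k)$, we therefore have
\begin{equation}\label{e:chain}
N\le C(t+\log q),\qquad D(\zeta_{k+1},\rho_{k+1}/8)\subset D(\zeta_k,\rho_k/2).
\end{equation}
On all the discs $D_k=D(\zeta_k,\rho_k)$ we have $q^{-C_1}\le|m|\le Cq$, where $C_1$ is independent of $K$ and $t$. \emph{We now fix an integer $K\ge2C_1+10$.}

\smallskip
\emph{Step 3. Counting attracting cycles.}
For $\zeta\in\bigcup_kD_k$ and $|\tau|\le q^{-C_1-7}$, estimate \eqref{e:G} gives $\partial_\tau G=q^2m(\zeta)(1+O(1/q))$. Hence
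\[
G(\tau,\zeta)-\zeta=X(\zeta)+\tau q^2m(\zeta)(1+O(1/q)).
\]
Since $X=O(q^{-2C_1-8})$, Rouch\'e's theorem shows that this has exactly one zero $\tau=\Theta(\zeta)$ in that range. The function $\Theta$ is holomorphic, and
\begin{equation}\label{e:Theta}
X=-q^2m\,\Theta\,(1+O(1/q)).
\end{equation}

The point $\Psi(\zeta)$ is periodic for $e^{\Theta(\zeta)}f$, and its period is $q$ by \eqref{e:orb}. Differentiating $G(\Theta(\zeta),\zeta)=\zeta$ shows that its multiplier is
\[
\partial_\zeta G=1-\Theta'(\zeta)\,\partial_\tau G .
\]
Suppose $\zeta\in D_k$, $\Theta'(\zeta)\neq0$ and $|\arg(m(\zeta_k)\Theta'(\zeta))|<\pi/8$. Then $\Theta'\partial_\tau G$ has argument in $(-\pi/4,\pi/4)$. It has modulus $O(1/q)$ by \eqref{e:G}. So the cycle is attracting.

The disc $D_k$ has diameter less than $1$. By \eqref{e:orb}, distinct points of $D_k$ with the same value of $\Theta$ therefore give distinct cycles of the same map. By (F3), Lemma~\ref{l:WV} applies to $\Theta$ on $D_k$, with $s=|S|$. Using \eqref{e:chain} and \eqref{e:Theta}, we obtain
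\[
|X(\zeta_*)|\le q^Ce^{Ct}\sup_{D_0}|X| .
\]

Finally, $f^q(\Psi(\zeta))-\Psi(\zeta)=\Psi(\zeta+X(\zeta))-\Psi(\zeta)$. By Koebe distortion, its modulus is comparable to $|\Psi'(\zeta)X(\zeta)|$. On the discs $D_k$ we have $cq^{-2}e^{-t}\le|\Psi'|\le C$, and $\Psi(D_0)\subset U_t$. So the required bound holds on the curve $\Psi(\{\re\zeta=x\})$. This curve encloses $U_\kappa$, and the maximum principle finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{t:key} and~\ref{B}}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Take $K$ from Proposition~\ref{p:dbl}, and then $K'$ from Proposition~\ref{p:ext}. Let $n$ be large and resonant. Take an $n$-chart $\psi$ of radius $r=R_ne^{-\kappa/(2q)}$, and an $(n+1)$-chart $\tilde\psi$ of radius $\tilde r=R_{n+1}e^{-\kappa/(2q)}$. The sets $U_t$ refer to $\psi$.

Since $re^{\kappa/q}>R_n$, Proposition~\ref{p:ext} forces
\[
\sup_{U_\kappa}|f^q-\id|>q^{-K'} .
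\]
In the chart $\tilde\psi$, the map $f^q$ has the form $\lambda^qw\exp O(qQ^{-K})=w(1+O(1/Q))$. The map $\tilde\psi$ is also an $n$-chart, so \eqref{e:koebe} gives
\[
|f^q-\id|\le Cq/Q\quad\text{on }\tilde\psi(\D_{\tilde rq^{-3/q}}).
\]
By Lemma~\ref{l:cmp}(b), this set contains $U_t$ for $t=q\log(R_n/R_{n+1})+4\log q$. Proposition~\ref{p:dbl} now gives
\[
q^{-K'}\le q^{5C_2}\Big(\frac{R_n}{R_{n+1}}\Big)^{C_2q}\,\frac{Cq}Q .
\]
This is the required inequality, with $c_*=1/C_2$. For non-resonant $n$ the inequality is trivial once $C_*\ge c_*K$.
\end{proof}

Sum the inequality over all levels greater than $n$, and use $R_k\ge1$ and \eqref{e:cf}. For large $n$ this gives
\begin{equation}\label{e:sum}
c_*T_n-C\frac{\log q_{n+1}}{q_{n+1}}\le\log R_{n+1}\le\log(2B).
\end{equation}
So $T_n$ is finite, and $\alpha$ is a Brjuno number. Together with Brjuno's theorem, this proves Theorem~\ref{B}. \qed

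\section{The condition $\alpha\in\cS$ is sufficient}

Write $\phi(w)=\sum b_kw^k$. A sequence \emph{decays rapidly} if it is $O(k^{-j})$ for every $j$.

\begin{lemma}\label{l:smooth}
The disc $\Delta$ is smooth if and only if $(b_k)$ decays rapidly. In that case $\phi$ extends to a diffeomorphism $\overline\D\to\overline\Delta$, and $\overline\Delta\cap\Sigma=\emptyset$.
\end{lemma}
\begin{proof}
If $\Delta$ is smooth, then $\phi\in C^\infty(\overline\D)$ by the Kellogg--Warschawski theorem \cite[Chapter 3]{Po}. So $(b_k)$ decays rapidly.

Conversely, rapid decay gives $\phi\in C^\infty(\overline\D)$. Set $E=\{w\in\partial\D:\phi(w)=z_*\}$, which is empty if $f$ is rational. We first show that $E$ is always empty, using the estimate of Eremenko and Lyubich \cite{EL}.

Suppose $w_0\in E$, and put $v=\phi(\lambda w_0)$. Let $z=\phi(sw_0)$ with $s\nearrow1$. Then $z\to z_*$ and $f(z)\to v$. By (F2), for small $\varrho$ this path ends in a simply connected domain in $\C\setminus\{z_*\}$ that $\log(f-v)$ maps conformally onto $\{\re\xi<\log\varrho\}$. The image of this domain under $\log(z-z_*)$ contains no disc of radius greater than $\pi$. So Koebe's theorem gives
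\[
\Big|\frac{d\log(z-z_*)}{d\log(f(z)-v)}\Big|\le\frac{4\pi}{\log(\varrho/|f(z)-v|)}\longrightarrow0 .
\]
If $\phi'(w_0)$ and $\phi'(\lambda w_0)$ are both non-zero, the left side tends to $1$, a contradiction. This settles the case in which $\Delta$ is known to be smooth, because then $\phi'\ne0$ on $\overline\D$, again by Kellogg--Warschawski.

In general, the same estimate shows that along this path
\begin{equation}\label{e:tract}
\frac{|\phi'(sw_0)|}{|\phi(sw_0)-z_*|}=o\Big(\frac{|\phi'(s\lambda w_0)|}{|\phi(s\lambda w_0)-v|}\Big)=o\Big(\frac1{1-s}\Big).
\end{equation}
The last step is Koebe's theorem, since $v\notin\Delta$. Integrating \eqref{e:tract} gives $|\phi(sw_0)-z_*|\ge(1-s)^{o(1)}$. This contradicts the fact that $\phi$ is Lipschitz. So $E=\emptyset$.

As $f(\Delta)=\Delta$ is bounded, $\overline\Delta$ contains no pole either. Thus $f$ is holomorphic near $\overline\Delta$, and $f(\phi(w))=\phi(\lambda w)$ on $\overline\D$. We finish as in \cite{ABC20}. If $\phi'(w)=0$ for some $w\in\partial\D$, then $\phi'$ vanishes at all the points $\lambda^jw$, hence identically. If $\phi(w_1)=\phi(w_2)$ with $w_1,w_2\in\partial\D$, then $\phi(w)=\phi(ww_2/w_1)$ on a dense subset of $\partial\D$. This identity then holds on $\D$, so $w_1=w_2$. Therefore $\phi$ is an embedding of $\overline\D$.
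\end{proof}

The lemma also proves the last sentence of Theorem~\ref{A}, since $z_*$ is the point $\infty$ of the original coordinate.

\begin{prop}\label{p:coef}
For all large $n$ and all $k$ with $q_n<k\le q_{n+1}$,
\[
|b_k|\le k^C\exp(-c_*kT_n).
\]
\end{prop}
\begin{proof}
Let $\psi=\sum a_jw^j$ be an $(n+1)$-chart of radius $r$, with $u=\sum u_jw^j$. Put $\eps=Q^{-K}$ and $\rho=re^{-\eps}$. Then $|a_j|\rho^j\le B$ and $|u_j|\rho^j\le\eps$. Near $0$, write $\phi(w)=\psi(we^{v(w)})$ with $v(0)=0$. The functional equation for $\phi$ becomes
\[
v(\lambda w)-v(w)=u(we^{v(w)}).
\]
For a power series $y=\sum y_jw^j$, put $\|y\|_k=\sum_{j\le k}|y_j|\rho^j$. These seminorms are submultiplicative, so $\|w^je^{jv}\|_k\le\rho^j\exp(j\|v\|_{k-1})$ for $j\ge1$. For $1\le k<Q$, \eqref{e:cf} gives
\[
\|v\|_k\le\frac Q2\sum_{j=1}^k\eps\exp(j\|v\|_{k-1})\le\frac{Q^2\eps}2\exp(Q\|v\|_{k-1}).
\]
By induction, $\|v\|_k\le1/Q$ for $k<Q$. Therefore, for $k\le Q$,
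\[
|b_k|\rho^k\le\sum_{j=1}^kB\exp(j\|v\|_{k-1})\le eBk .
\]
Letting $r\to R_{n+1}$, we get $|b_k|\le CkR_{n+1}^{-k}$. Now use \eqref{e:sum} and the inequality $(\log Q)/Q\le(\log k)/k$.
\end{proof}

For $k>q_n$ we have $kT_n\ge(q_nT_n/\log q_n)\log k$. So if $\alpha\in\cS$, then $(b_k)$ decays rapidly, and $\Delta$ is smooth.

\section{The condition $\alpha\in\cS$ is necessary}

We first bound the radius of a very accurate chart from above.

\begin{lemma}\label{l:KAM}
There are absolute constants $\delta_*,C_3>0$ such that the following holds for large $n$. If $0<\delta\le\delta_*$ and there is an $(r,\delta/q_{n+1})$-chart, then
\[
\log r\le C_3(\delta^{1/8}+T_n).
\]
\end{lemma}
\begin{proof}
\emph{One step.} Let $\psi$ be an $(r,\eps)$-chart with $\eps=\delta/q_m$ and $\delta\le\delta_*$. Put
\[
\sigma=\delta^{1/8}+\frac{\log(1/\delta)}{q_m},\qquad
v(w)=\sum_{0<k<q_m}\frac{u_kw^k}{\lambda^k-1},\qquad H(w)=we^{-v(w)} .
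\]
On $|w|\le re^{-2\sigma}$ we have $|u_kw^k|\le\eps e^{-k\sigma}$. By \eqref{e:cf}, on this disc
\[
|v|\le\delta/\sigma\le\delta^{3/4}\sigma,\qquad |wv'|\le\delta/\sigma^2\le\delta^{3/4}.
\]
So $H$ is starlike, hence univalent, on this disc, and $H(\D_{re^{-3\sigma}})\supset\D_{re^{-4\sigma}}$. On $\D_{re^{-3\sigma}}$ we have $H\circ g=\lambda He^{\tilde u}$, where
\[
\tilde u(w)=\sum_{k\ge q_m}u_kw^k+v(\lambda w)-v(g(w)).
\]
If $\delta_*$ is small, then
\[
|\tilde u|\le\eps e^{-q_m\sigma}(1+1/\sigma)+\eps\delta^{3/4}\le\eps\delta^{1/2}.
\]
Thus $\psi\circ H^{-1}$ is an $(re^{-4\sigma},\delta^{3/2}/q_m)$-chart.

\emph{Iteration.} Start with $m=n+1$, and repeat the step as long as the current $\delta$ exceeds $q_{m+1}^{-9}$. The successive values of $\log(1/\delta)$ form a geometric progression bounded by $9\log q_{m+1}$. So $\log r$ decreases in total by at most
\[
C\delta_{\rm start}^{1/8}+C\frac{\log q_{m+1}}{q_m},
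\]
with $C$ absolute. Then pass to level $m+1$ with $\delta_{\rm start}=q_{m+1}^{-8}$, and continue in the same way. We obtain charts whose errors tend to $0$ and whose radii are at least
\[
r_\infty=r\exp(-C_3(\delta^{1/8}+T_n)).
\]

A subsequence converges on $\D_{r_\infty}$ to a normalized univalent map $\psi_\infty$ with $f(\psi_\infty(w))=\psi_\infty(\lambda w)$. Its image cannot contain $z_*$, since $f$ would then be bounded near $z_*$. So the image lies in $\Delta$, and $r_\infty\le1$ by the Schwarz lemma.
\end{proof}

\begin{prop}\label{p:nec}
Suppose that $\Delta$ is smooth, and let $A\ge1$. For all large $n$ there is a $(q^{A/q},q^{-8}/Q)$-chart.
\end{prop}
\begin{proof}
Put $a=c_*/2$. Fix $L\ge K$ with $aL>C_*+3$ and $L\ge8+2(A+6)/a$.

\smallskip
\emph{Case 1: $Q\le q^L$.}
Let $N=\lfloor\sqrt q\rfloor$ and $\phi_N(w)=\sum_{k\le N}b_kw^k$. By rapid decay, $\phi_N(e^{3/N}w)\to\phi(w)$ in $C^1(\overline\D)$. By Lemma~\ref{l:smooth}, for large $N$ the maps $\phi_N$ are uniformly bi-Lipschitz on $\D_{e^{3/N}}$. Their images lie in a fixed neighbourhood of $\overline\Delta$ on which $f$ is holomorphic and bounded.

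The function $f(\phi_N(w))-\phi_N(\lambda w)$ is uniformly bounded on $\D_{e^{3/N}}$. On $\D$ it is $O(N^{-j})$ for every $j$. By the three circles theorem, it is $O(N^{-j})$ for every $j$ on $\D_{e^{2/N}}$ as well.

Hence $\phi_N^{-1}\circ f\circ\phi_N$ is defined on $\D_{e^{2/N}}$. By the Schwarz lemma, it equals $\lambda w(1+O(N^{-j}))$ there for every $j$. So $\phi_N$ is an $(e^{1/N},q^{-8-L})$-chart for large $n$. This suffices, since $e^{1/N}\ge q^{A/q}$ and $q^{-8-L}\le q^{-8}/Q$.

\smallskip
\emph{Case 2: $Q>q^L$.}
Then $n$ is resonant. By Theorem~\ref{t:key}, $R_n^q\ge Q^{c_*}q^{-C_*}>Q^aq^3$. So there is an $n$-chart $\psi$ of radius $(Q^aq^3)^{1/q}$.

By Lemma~\ref{l:cmp}(a), the map $H=\Lambda\circ\psi$ equals $w\exp O(q^{-3})$ on $\D_{Q^{a/q}}$. Put $r_1=Q^{a/q}e^{-1/q}$. Cauchy's estimate gives $wH'/H=1+O(q^{-2})$ on $\D_{r_1}$, so $H$ is univalent there. Consider the germ
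\[
\mathcal E=\log\frac{\Lambda\circ f}{\lambda\Lambda},\qquad \mathcal E(0)=0 .
\]
The function $\mathcal E\circ\psi=\log(H\circ g/(\lambda H))$ is holomorphic and bounded by $1$ on $\D_{r_1}$.

On $\Delta$ there is a much better bound. The coefficients $\ell_k$ of $\log(\phi(w)/w)$ decay rapidly. Formula \eqref{e:Lam} for the chart $\phi$ gives
\[
\mathcal E(\phi(w))=\sum_{k\ge1}\ell_k\,d_k^2\,(\lambda^k-1)w^k,\qquad d_k=\frac1q\sum_{j=0}^{q-1}\lambda^{jk}.
\]
We have $|d_k|\le1$, and
\[
|d_k(\lambda^k-1)|=\frac{|\lambda^{qk}-1|}q\le\frac{2\pi k}{qQ}.
\]
For $k<q$, this and \eqref{e:cf} give $|d_k|\le\pi k/Q$. Hence on $\Delta$, for large $n$,
\[
|\mathcal E|\le\frac{2\pi}{qQ}\Big(\frac\pi Q\sum_{k<q}k^2|\ell_k|+\sum_{k\ge q}k|\ell_k|\Big)\le\frac{q^{-L}}Q .
\]
By Lemma~\ref{l:cmp}(b), $\psi(\D_{q^{-4/q}})\subset\Delta$. So the same bound holds for $\mathcal E\circ\psi$ on $\D_{q^{-4/q}}$.

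Apply the three circles theorem with radii $q^{-4/q}<q^{(A+2)/q}<r_1$. The weight of the outer circle is
\[
\vartheta=\frac{(A+6)\log q}{a\log Q-1+4\log q}\le\frac{(A+6)\log q}{a\log Q}.
\]
Since $q^LQ\le Q^2$, on $\D_{q^{(A+2)/q}}$ we get
\[
|\mathcal E\circ\psi|\le\Big(\frac{q^{-L}}Q\Big)^{1-\vartheta}\le\frac{q^{-L+2(A+6)/a}}Q\le\frac{q^{-8}}Q .
\]
The inverse $H^{-1}$ is defined on $\D_{q^{A/q}}$ and maps it into $\D_{q^{(A+1)/q}}$. So $\psi\circ H^{-1}$ is the required chart, with $u=\mathcal E\circ\psi\circ H^{-1}$.
\end{proof}

Suppose now that $\Delta$ is smooth, and let $A\ge1$. Proposition~\ref{p:nec} and Lemma~\ref{l:KAM}, with $\delta=q_n^{-8}$, give
\[
\frac{A\log q_n}{q_n}\le C_3\Big(\frac1{q_n}+T_n\Big)
\]
for all large $n$. Since $A$ is arbitrary, $q_nT_n/\log q_n\to\infty$. The number $\alpha$ is Brjuno by Theorem~\ref{B}, so $\alpha\in\cS$. This completes the proof of Theorem~\ref{A}. \qed

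\end{document}
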